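\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{ques}{Question}[section]
\newtheorem{clai}{Claim}

\def\RR{{\mathbb R}} \def\ZZ{{\mathbb Z}} \def\QQ{{\mathbb Q}}
\def\cB{{\mathcal B}} \def\cC{{\mathcal C}} \def\cF{{\mathcal F}}
\def\cG{{\mathcal G}} \def\cH{{\mathcal H}} \def\cS{{\mathcal S}}

\title[Anosov flows and random $3$-manifolds]{\bf A random $3$-manifold carries no Anosov flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dehn-Goodman-Fried surgeries produce Anosov flows on a great variety of hyperbolic $3$-manifolds, and it has been asked whether most fibered hyperbolic manifolds carry one. We prove that almost none does. If $\varphi$ is given by a long random walk on the mapping class group of a closed surface of genus at least $2$, then with probability tending to $1$ there is no Anosov flow
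\begin{itemize}
\item on the mapping torus of $\varphi$, nor on that of any power of $\varphi$;
\item on the manifold obtained by gluing two handlebodies by $\varphi$.
\end{itemize}
The flows are not assumed to be transitive or to have orientable foliations.

The main step is that a knot of small rational genus is isotopic to a closed transversal of any orientable Anosov foliation. This also implies that, for every non-trivial knot in $S^3$, the surgeries carrying an Anosov flow have density zero.
\end{abstract}

\maketitle

{\footnotesize\textbf{AMS classification: 37D20, 57K32, 57R30, 60B15}}

\section{Introduction}

\subsection{General setting}
All the $3$-manifolds carrying flows in this paper are closed, connected and orientable.

The surgeries of Goodman \cite{Go} and Fried \cite{Fr} turn one Anosov flow into infinitely many others. Bonatti and Iakovoglou \cite{BI} show how flexible this operation is: starting from a suspension, they obtain large families of $\RR$-covered and of non-$\RR$-covered flows on hyperbolic manifolds. Behind these constructions lies the basic problem of the subject, which is to know \emph{which manifolds carry an Anosov flow}. The answer is known for Seifert manifolds \cite{Gh,Ba}. For hyperbolic manifolds, even the typical behaviour has remained unknown.

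Recently B\'eguin, Bonatti, Ma and Yu \cite{BBMY} used surgeries to build Anosov flows on a family of mapping tori whose monodromies realise, in homology, a whole finite index subgroup of $Sp(2g,\ZZ)$. They ask the following.

\begin{ques}[{\cite[Question 1.1]{BBMY}}]\label{q.most}
Do most, or almost all, closed fibered hyperbolic $3$-manifolds carry an Anosov flow?
\end{ques}

Few obstructions are available for hyperbolic manifolds. The examples of Roberts, Shareshian and Stein \cite{RSS} and of Calegari and Dunfield \cite{CD} have no taut foliation at all, and this never happens for a fibered manifold. Yu \cite{Yu} studies the surgeries on the figure-eight knot by means of branched surfaces specific to that knot. Using Floer homology, Boyer, Gordon, Hu and McCoy \cite{BGHM} find rational homology spheres with no co-oriented taut foliation of Euler class zero, hence with no Anosov flow having orientable foliations. Finally, as reported in \cite{BBMY}, Hedden, Raoux and Van Horn-Morris have announced that certain fibered manifolds, such as the $0$-surgeries on hyperbolic $L$-space knots, carry no Anosov flow with orientable foliations. All these results concern special families.

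\subsection{Statement of the main result}
Let $\Sigma$ be a closed oriented surface of genus $g\geq2$, seen as the boundary of a handlebody $H$. For $\varphi$ in the mapping class group $Mod(\Sigma)$, we write $M_\varphi$ for the mapping torus of $\varphi$ and $H\cup_\varphi H$ for the manifold obtained by gluing two copies of $H$ by $\varphi$.

We use the model of random manifolds of Dunfield and Thurston \cite{DT}. Fix a finitely supported probability measure on $Mod(\Sigma)$ whose support generates $Mod(\Sigma)$ as a semigroup. Let $h_1,h_2,\dots$ be independent with this law, and put $\varphi_k=h_k\circ\dots\circ h_1$.

\begin{theo}\label{t.random}
With probability tending to $1$ as $k\to\infty$, none of the manifolds
$$H\cup_{\varphi_k}H\qquad\mbox{and}\qquad M_{\varphi_k^d},\quad d\geq 1,$$
carries an Anosov flow.
\end{theo}

These manifolds are hyperbolic with probability tending to $1$, by the work of Maher and Rivin \cite{Ma1,Ma2,Ri}. So Question~\ref{q.most} has a negative answer in every genus. Fenley and Potrie \cite{FP} proved that a hyperbolic $3$-manifold with a partially hyperbolic diffeomorphism (with splitting $E^s\oplus E^c\oplus E^u$ into line fields) carries an Anosov flow. We therefore get:

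\begin{coro}
With probability tending to $1$, the manifolds of Theorem~\ref{t.random} are hyperbolic and admit no such partially hyperbolic diffeomorphism.
\end{coro}

Potrie has asked whether every hyperbolic $3$-manifold has a finite cover carrying an Anosov flow (see \cite[Question 1.13]{BBMY}). We do not answer this question. Theorem~\ref{t.random} shows that, for a typical fibered manifold, the cyclic covers given by the fibration do not suffice.

\subsection{Knots of small rational genus and surgeries}
Let $K$ be an oriented knot in $M$. A \emph{rational Seifert surface} of $K$ is a compact connected oriented surface $S$, properly embedded in the exterior of $K$, whose boundary components are parallel, coherently oriented, and wind positively along $K$. The total number $p\geq1$ of times that $\partial S$ winds along $K$ is the \emph{degree} of $S$. Up to a factor $2$, the infimum of $|\chi(S)|/p$ is the rational genus studied by Calegari and Gordon \cite{CG}. Our main tool is the following.

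\begin{theo}\label{t.transverse}
Let $X$ be an Anosov flow on $M$ with orientable foliations. Let $K\subset M$ be a knot having a rational Seifert surface $S$ of degree $p$ with
$$\chi(S)<0\qquad\mbox{and}\qquad p\geq 40\,|\chi(S)|.$$
Then $K$ is isotopic to a knot transverse to the weak stable foliation of $X$.
\end{theo}

The hypothesis on $K$ does not involve the flow, so one knot can be used to test all the Anosov flows of $M$. The core of a Dehn filling satisfies this hypothesis for most slopes, which gives a first application.

\begin{theo}\label{t.knots}
Let $J\subset S^3$ be a knot of genus $g\geq1$ and let $p/q$ be a slope with $|p|\geq 80(2g-1)$. If the $p/q$-surgery on $J$ carries an Anosov flow, then there is an integer $a$ such that
$$|a|\leq 2g-1\qquad\mbox{and}\qquad 2(aq-1)\equiv0 \pmod p.$$
If the foliations of the flow are orientable, one can take $aq\equiv1\pmod p$.
\end{theo}

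For each such $p$ this leaves at most $8g-4$ residues for $q$ modulo $p$. Among the slopes with $|p|,|q|\leq R$, whose number is of order $R^2$, only $O(R\log R)$ can therefore give a manifold with an Anosov flow.

For foliations which are \emph{assumed} to be transverse to the core of the surgery, the congruence is due to Hu \cite{Hu}, and we use her Euler class computation. What is new in Theorem~\ref{t.knots} is that it applies to every Anosov flow.

\subsection{Structure of the paper}
Section~\ref{s.prelim} collects classical facts. Theorem~\ref{t.transverse} is proved in Section~\ref{s.transverse}. We borrow the upper and lower discs of Gabai's thin position \cite{Ga1}. As there is no height function here, there is no width to minimise. We replace it by a limiting argument, and use the fact that the leaves are planes or annuli.

In Section~\ref{s.winding} we measure how the flow winds around a transverse knot. This proves Theorem~\ref{t.knots}. It also shows that a framed knot with small rational genus and small self-linking must be \emph{even} for the spin structure defined by the flow.

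The last two sections look for an \emph{odd} such knot. Every spin structure on $\Sigma$ has an odd non-separating curve $c$. In Section~\ref{s.twists} we show that a large Dehn twist along $c$ in the gluing word yields the required knot, provided that a linear recurrence in $H^1(\Sigma;\RR)$ has a small solution. In Section~\ref{s.random} we use Lyapunov exponents to show that this happens somewhere in a long random word.

\section{Anosov foliations, knots and surfaces}\label{s.prelim}

\subsection{The weak stable foliation}
Let $X$ be an Anosov flow on $M$, with splitting $TM=\RR X\oplus E^s\oplus E^u$. By structural stability we may assume that $X$ is smooth. Since $M$ is orientable, $E^s$ is orientable along a loop if and only if $E^u$ is. We then say that \emph{the foliations are orientable} along this loop. They are orientable on a cover of $M$ of degree at most $2$, which we call the \emph{orientation cover}.

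Until the end of Section~\ref{s.transverse} the foliations are orientable. We write $\cF$ for the weak stable foliation. It is of class $C^1$ with smooth leaves \cite{HPS}. We fix a co-orientation, which gives a local meaning to \emph{above} and \emph{below}. A path contained in a leaf is called \emph{horizontal}. We use the following standard properties; the second one comes from Novikov's theorem (see \cite{CC}).

\begin{itemize}
\item[(F1)] Every leaf is a plane or an annulus. The holonomy of an essential loop in a leaf is a contraction or an expansion.
\item[(F2)] No closed transversal is null-homotopic. In the universal cover $\tilde M$, every leaf is a properly embedded plane. It separates $\tilde M$ and meets each transversal at most once.
\end{itemize}

\subsection{General position}\label{ss.general}
A knot is \emph{generic} if it is transverse to $\cF$ except at finitely many \emph{vertices}, which are strict local maxima or minima of the transverse coordinate. The open arcs between consecutive vertices are its \emph{sides}. They are alternately ascending and descending.

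Let $S$ be a rational Seifert surface of degree $p$ of a generic knot $K$ with $v>0$ vertices. We extend $S$ radially to $K$. Thus the interior of $S$ is embedded in $M\setminus K$, and $\partial S\to K$ is an orientation preserving covering of degree $p$. Through this covering, $\partial S$ has $pv$ vertices and $pv$ sides. By an isotopy of $S$ we arrange that:
\begin{itemize}
\item all the sheets of $S$ leave each maximum of $K$ strictly downwards, and each minimum strictly upwards;
\item $S$ is transverse to $\cF$ except at finitely many interior points, which are centers or saddles and lie in distinct leaves of $\cF$.
\end{itemize}
The first condition is obtained by squeezing the sheets into a small angle near each vertex. The second is the usual general position (see \cite{CC}, and \cite{So} for foliations of low regularity).

The foliation $\cF$ induces an oriented singular foliation $\cG$ on $S$. It enters $S$ through the ascending sides and leaves through the descending ones. Each vertex of $\partial S$ is surrounded by small arcs of $\cG$.

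A point of $\partial S$ is \emph{regular} if its leaf of $\cF$ contains no tangency and no vertex. All but countably many points are regular. The leaf of $\cG$ through a regular point is either an infinite \emph{ray}, or a compact arc joining two sides of opposite directions. We need two elementary facts.

\begin{itemize}
\item[(G1)] If a segment of a leaf of $\cG$ crosses a transversal arc twice, then it meets a simple closed transversal of $\cG$, which can be taken arbitrarily close to the union of the segment and the arc. A closed transversal always crosses $\cG$ in the same direction, so it cannot meet a compact leaf which separates $S$.
\item[(G2)] Let $Q\subset S$ be a closed disc bounded by arcs of $\partial S$ and horizontal arcs. Then $Q$ contains no ray. If the endpoints of a sequence of horizontal arcs of $Q$ converge to two distinct points, then these two points are joined by a horizontal arc of $Q$.
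\end{itemize}

To check (G2), lift $Q$ to $\tilde M$. By (F2), each leaf meets the lift in a compact finite graph. A Hausdorff limit of horizontal arcs is connected and locally contained in one plaque, so it lies in one of these graphs. Note that horizontal arcs are allowed to pass through saddles.

\section{Knots of small rational genus: proof of Theorem~\ref{t.transverse}}\label{s.transverse}

In this section $K$ and $S$ satisfy the hypotheses of Theorem~\ref{t.transverse}, and we write $\chi=\chi(S)$.

\begin{lemm}\label{l.order}
We have $8[K]\neq0$ in $H_1(M;\ZZ)$.
\end{lemm}
\begin{proof}
The surface $S$ has at most $2-\chi\leq3|\chi|$ boundary components. So each of them winds $p_0\geq 40/3$ times along $K$. Let $N$ be the exterior of $K$. The class of a boundary component is primitive and spans the kernel of $H_1(\partial N;\QQ)\to H_1(N;\QQ)$. If $j[K]=0$, this kernel contains an integral class winding $j$ times along $K$. Hence $p_0$ divides $j$.
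\end{proof}

Choose $K$ generic, with the least number $v$ of vertices in its isotopy class. \emph{We assume for the rest of the section that $v\geq2$}, and we will contradict Lemma~\ref{l.order}. The surface $S$ is put in the position of Section~\ref{ss.general}.

\subsection{Upper and lower discs}

\begin{defi}
An \emph{upper disc} for a generic knot $K'$ is an embedded disc $D\subset M$ with $\partial D=\alpha\cup\kappa$, where $\alpha$ is a horizontal arc and $\kappa=D\cap K'$ is an arc of $K'$ containing exactly one vertex, this vertex being a maximum interior to $\kappa$. \emph{Lower discs} are defined in the same way with a minimum.
\end{defi}

\begin{lemm}\label{l.cancel}
Let $K'$ be a generic knot isotopic to $K$ and having $v$ vertices. Let $D$ be an upper disc and $D'$ a lower disc for $K'$. If $D\cap D'\subset K'$, then $D\cap D'=\emptyset$.
\end{lemm}
\begin{proof}
Write $\partial D=\alpha\cup\kappa$ and $\partial D'=\alpha'\cup\kappa'$. First observe that $D$ can be shrunk so that $\kappa$ ends at any given point $x$ interior to $\kappa$, other than the vertex. Indeed, by (F2), the lifted leaf through $x$ crosses the boundary of a lift of $D$ at exactly two points. After a small perturbation of the interior of $D$ the leaf is transverse to this lift. The intersection then contains an arc joining the two points, which cuts off the smaller upper disc. The same holds for $D'$.

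Suppose that $\kappa\cap\kappa'\neq\emptyset$. By shrinking, we arrange that $\kappa$ and $\kappa'$ share an endpoint. If their interiors still meet, then $v=2$ and they overlap on the other side of $K'$. In that case we shrink again, to a point of this overlap. So we may assume that $\kappa$ and $\kappa'$ share an endpoint and have disjoint interiors.

The two discs give an isotopy of $K'$ which replaces $\kappa\cup\kappa'$ by the horizontal curve $\alpha\cup\alpha'$. If this curve is an arc, the sides just before and just after it have the same direction. By tilting the arc we obtain a generic knot with $v-2$ vertices. If the curve is closed, it is essential in its leaf by Lemma~\ref{l.order}. By (F1) it can then be perturbed into a closed transversal. Both cases contradict the minimality of $v$.
\end{proof}

\subsection{An essential leaf on every side}
By an \emph{upper disc of $S$} we mean a disc cut off from $S$ by the leaf of $\cG$ through a regular point, and containing exactly one vertex of $\partial S$, which is a maximum. Since $v\geq2$, it embeds in $M$ as an upper disc. \emph{Lower discs of $S$} are defined likewise. As $S$ is not a disc, an upper disc and a lower disc of $S$ are disjoint in $S$.

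\begin{lemm}\label{l.marked}
Every side of $\partial S$ contains a regular point whose leaf cuts off neither an upper disc nor a lower disc of $S$.
\end{lemm}
\begin{proof}
Suppose that this fails for some side. The regular points near its top give upper discs, and those near its bottom give lower discs. So there is a point $x$ of the side such that all regular points above $x$ give upper discs and all those below $x$ give lower discs. Let $L$ be the leaf of $\cF$ through $x$.

Follow $\cG$ from $x$ into $S$. On reaching a saddle, continue along the other separatrix of the adjacent sector which lies above $L$. This defines a path $\gamma$. The leaves starting slightly above $x$ follow $\gamma$ for an arbitrarily long time. If $\gamma$ never returned to $\partial S$, it would cross some transversal arc twice, and so would those leaves. They separate $S$, so (G1) forbids this. Hence $\gamma$ is a compact path ending on a side of $\partial S$, and it is a limit of arcs which cut off upper discs.

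The path $\gamma$ meets a saddle $\sigma$, since otherwise the leaves starting slightly below $x$ would also cut off upper discs. This saddle is the only tangency in $L$. Push the interior of $S$ slightly off itself in both normal directions, keeping the boundary on $K$. This gives two surfaces $S^-$ and $S^+$ with disjoint interiors, where $S^-$ passes below $\sigma$ and $S^+$ passes above it.

Near $\sigma$, the plaque of $L$ meets $S^-$ in two arcs which run along the two upper sectors. Along the rest of $\gamma$, the surface $S$ is transverse to $L$. So $L\cap S^-$ contains an arc which starts at $x$ and follows $\gamma$. This arc cuts off an upper disc from $S^-$. Symmetrically, an arc of $L\cap S^+$ starting at $x$ cuts off a lower disc from $S^+$. These two discs meet only along $K$ and both contain $x$, contradicting Lemma~\ref{l.cancel}.
\end{proof}

On each side of $\partial S$ we choose one point given by Lemma~\ref{l.marked}. These $pv$ points, and their leaves in $\cG$, are called \emph{marked}.

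\begin{lemm}\label{l.essential}
No marked leaf cuts off a disc from $S$.
\end{lemm}
\begin{proof}
Otherwise, take an innermost such disc. It contains an odd number of vertices, and this number is not $1$. So it contains a whole side of $\partial S$. By (G2) the marked leaf of that side is an arc, and it cuts off a smaller disc.
\end{proof}

\subsection{A long string of folds}

\begin{defi}
A \emph{fold} is a rectangle $Q\subset S$ bounded by two horizontal arcs, its \emph{ends}, and by two arcs of $\partial S$, its \emph{left} and \emph{right edges}, each edge containing exactly one vertex. It is an \emph{upper fold} if both vertices are maxima and a \emph{lower fold} if both are minima. The vertices divide the edges into four \emph{legs}. Two legs joined by an end are said to \emph{face} each other.
\end{defi}

An arc of transverse intersection with a leaf joins two legs of opposite directions. So, in a fold, \emph{such an arc joins either the two legs of one edge or two facing legs}.

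\begin{prop}\label{p.string}
The surface $S$ contains a rectangle which is divided by marked leaves into $4v+4$ consecutive folds, alternately upper and lower.
\end{prop}
\begin{proof}
We first get rid of the rays. There is a finite family $\cC$ of disjoint simple closed transversals in the interior of $S$ meeting every marked ray. Indeed, a ray which misses the curves already chosen accumulates at a non-singular interior point outside these curves, and (G1) provides one more curve.

Cut $S$ along $\cC$. The resulting surface $S'$ has Euler characteristic $\chi$, and it has no disc component by (F2). From each marked point, follow $\cG$ until the first return to $\partial S'$. The arcs so obtained are pairwise disjoint or equal. They are essential in $S'$ by Lemma~\ref{l.essential}.

Cut $S'$ along these arcs. To a piece $P$ with $e$ copies of arcs in its boundary, give the index $\chi(P)-e/2$. The indices add up to $\chi$. A rectangle (a disc with $e=2$) has index $0$, and every other piece has index at most $-e/6$. So at most $6|\chi|$ copies of arcs border a piece which is not a rectangle.

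Group the arcs into maximal chains of arcs joined by rectangles. Two consecutive marked points lie on sides of opposite directions, while $\cG$ crosses each curve of $\cC$ in a constant direction. It follows that a chain which has two marked points on one of its edges cannot have its other edge on $\cC$. In particular no chain closes up: it would fill an annulus of $S'$, with one boundary component in $\partial S$ and, since $S$ is not an annulus, the other one on $\cC$.

There are therefore at most $3|\chi|$ chains. Each has two edges, so one edge of one chain contains at least
$$\frac{pv}{6|\chi|}\geq\frac{20v}{3}\geq 4v+5$$
marked points. Call it the left edge. The right edge of this chain also lies in $\partial S$.

Consider the rectangle between the leaves of two consecutive marked points of the left edge. Its left edge contains one vertex, and its right edge contains an odd number of vertices. If there were three or more, the right edge would contain two whole consecutive sides. Their marked leaves belong to the chain, so they cross the rectangle. The left edge would then change direction at least three times, which it does not. So the rectangle is a fold. Its two vertices are of the same kind, because both edges leave an end upwards or both leave it downwards.
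\end{proof}

Passing from one fold of the string to the next moves each edge by one vertex along $K$. So we can choose three upper folds $Q_0,Q_1,Q_2$, at intervals of $2v$ folds, each lying between two lower folds of the string. Order the two ends of each fold along the string. For the three folds, the first end goes from the same side $s$ of $K$ to the same side $s'$ of $K$. The sides $s$ and $s'$ are distinct, as their directions are opposite. The rest of the proof consists in finding three horizontal arcs with the same \emph{endpoints}.

We begin by enlarging each $Q_r$ downwards. Let $a$ be one of its ends and let $Q'$ be the adjacent lower fold. Consider the horizontal arcs of $Q'$ joining the two legs of $Q'$ which touch $a$. By (G2) there is such an arc $a^*$ with lowest left endpoint. A leaf starting at a regular point of one of these legs, below $a^*$, cannot reach the facing leg. So it cuts off a lower disc of $S$. We add to $Q_r$ the region between $a$ and $a^*$, and we do so at both ends.

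From now on $Q_0,Q_1,Q_2$ denote the enlarged folds. They are pairwise disjoint in $S$. For a side $t$ of $K$, let $z_t$ be the supremum of the points of $t$ which belong to a lower disc of $S$. We have two properties.
\begin{itemize}
\item[(Q1)] The endpoints of the ends of $Q_r$ lie at or below the points $z_t$.
\item[(Q2)] The complement of the ends in $Q_r$ is disjoint, in $S$, from all lower discs of $S$.
\end{itemize}
The first holds by construction. For the second, note that the leaf bounding a lower disc cannot cross an end. Nor can it lie in $Q_r$, where every arc through a regular point either cuts off an upper disc or is parallel to a marked leaf. Finally, $Q_r$ contains maxima, so it does not lie inside a lower disc.

\subsection{Pushing down the maxima}
Let $W\subset M$ be the closure of the union of the lower discs of $S$ and of the six ends of the $Q_r$. We deform the pair $(K,S)$ by ambient isotopies which fix $W$. At each stage we have a generic knot $K'$ with $v$ vertices, and images $Q'_r$ of the three folds. The lower discs of $S$ remain lower discs for $K'$. We allow small perturbations of the interiors of the $Q'_r$, together with the following move.

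Let $D\subset Q'_r$ be an upper disc for $K'$ which is disjoint from the ends of $Q'_r$. Write $\partial D=\alpha\cup\kappa$, and assume that no endpoint of $\kappa$ is one of the points $z_t$. By (Q2) and Lemma~\ref{l.cancel}, $D$ is disjoint in $M$ from all the lower discs of $S$. So $\kappa$ stays strictly above the points $z_t$, and (Q1) and (Q2) give $D\cap W=\emptyset$. A \emph{push} along $D$ is an isotopy, supported near $D$ and away from $W$, which fixes $K'\setminus\kappa$ and takes $\kappa$ to an arc with a single maximum. This new arc can be chosen arbitrarily close to $\alpha$.

A point $y$ of $s$ or $s'$ is \emph{removable} if there is a finite sequence of moves, ending with a push, such that $y$ belongs to the arc $\kappa$ of this last push and of no earlier one. On each of $s$ and $s'$ the removable points form a non-empty interval reaching up to the maximum. Let $x\in s$ and $x'\in s'$ be the lower endpoints of these intervals. They lie at or above $z_s$ and $z_{s'}$, hence on the legs of all three folds. The points strictly below $x$ or $x'$ are never moved.

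\begin{prop}\label{p.arcs}
Each of the folds $Q_0,Q_1,Q_2$ of the original surface $S$ contains a horizontal arc joining $x$ to $x'$, parallel to its first end.
\end{prop}
\begin{proof}
Fix $r$. Let $x_0\in s$ and $x_0'\in s'$ be the endpoints of the first end of $Q_r$. Fix a lift of this end to $\tilde M$. It determines a lift of $Q'_r$ at every stage, and we work in these lifts. We order $s$ and $s'$ upwards, and we write $\tilde L(y)$ for the leaf of $\tilde M$ through $y$.

\begin{clai}\label{c.meets}
At every stage and for every $y\in(x_0,x)$, the leaf $\tilde L(y)$ meets the leg of $Q'_r$ facing the leg of $y$. The same holds for $y\in(x'_0,x')$.
\end{clai}

Suppose not. By (F2) the facing leg lies below $\tilde L(y)$, so it misses $\tilde L(y_1)$ for all $y_1\in(y,x)$. Choose $y_1$ so that its leaf in $M$ avoids the vertices of $K'$, the ends of $Q'_r$ and the points $z_t$. Perturb the interior of $Q'_r$ to make it transverse to $\tilde L(y_1)$. The arc of intersection starting at $y_1$ cannot end on the facing leg. So it cuts off an upper disc, along which we can push. Then $y_1$ is removable, although $y_1<x$. The argument for $s'$ is the same, and the claim follows.

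Apply the claim to the original fold. For $y\in(x_0,x)$, the leaf $\tilde L(y)$ meets $s'$ at a unique point $f(y)$. We show that $f(y)\leq x'$. Otherwise, some point of $s'$ strictly below $f(y)$ is removable. Take a sequence of moves which removes it. The arc $\alpha$ of the last push lies in a leaf strictly below $\tilde L(y)$. If the new arc is chosen close enough to $\alpha$, then the whole leg facing that of $y$ lies below $\tilde L(y)$. This contradicts Claim~\ref{c.meets}.

Symmetrically, the leaf through any point of $(x_0',x')$ meets $s$ in $(x_0,x]$. If $x=x_0$, it follows that $x'=x_0'$, and the first end is the required arc. Otherwise $f$ is an increasing bijection from $(x_0,x)$ onto $(x'_0,x')$. Let $y\in(x_0,x)$ be a regular point whose leaf avoids the points $z_t$. As $y$ is not removable, its leaf in $Q_r$ ends on the facing leg, hence at $f(y)$. Letting $y$ tend to $x$, we conclude by (G2).
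\end{proof}

\subsection{Concluding the proof of Theorem~\ref{t.transverse}}
Let $e_0,e_1,e_2$ be the arcs given by Proposition~\ref{p.arcs}. In $M$ they have the same endpoints $x\neq x'$ and disjoint interiors, and they lie in one leaf of $\cF$. By (F1) this leaf is a sphere with at most two punctures. The three arcs divide the sphere into three discs, and one of them contains no puncture. So, for some $r<r'$, the loop formed by $e_r$ and $e_{r'}$ is null-homotopic.

Now consider the rectangle of $S$ between $e_r$ and $e_{r'}$. Its oriented boundary consists of these two arcs and of two arcs of $\partial S$. Each of the latter goes exactly $2(r'-r)$ times around $K$, in the positive direction. Hence $4(r'-r)[K]=0$ in $H_1(M;\ZZ)$. Since $r'-r\in\{1,2\}$, this contradicts Lemma~\ref{l.order}. Therefore $v=0$. \qed

\section{The winding of the flow around a transverse knot}\label{s.winding}

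\subsection{The winding class}
Assume that the foliations of $X$ are orientable and that $K$ is transverse to $\cF$. Let $N$ be the complement of a thin open tube around $K$ foliated by meridian discs, and let $\mu\in H_1(\partial N;\ZZ)$ be the meridian. On $\partial N$ the plane field $T\cF$ has two non-vanishing sections: the vector field $X$, and a field $\nu$ tangent to the meridians. The angle from $\nu$ to $X$ defines a class $\theta\in H^1(\partial N;\ZZ)$.

\begin{lemm}\label{l.thurston}
We have $\theta(\mu)=\pm1$. Moreover $|\theta(\partial S)|\leq|\chi(S)|$ for every rational Seifert surface $S$ of $K$ with $\chi(S)<0$.
\end{lemm}
\begin{proof}
The first statement holds because $X$ is tangent to a meridian disc and does not vanish on it. Since $X$ does not vanish on $N$ either, $\theta(\partial S)$ is, up to sign, the value on $S$ of the Euler class of $T\cF$ relative to $\nu$.

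Thurston's inequality says that the Euler class of a co-oriented taut foliation, evaluated on a closed connected oriented embedded surface $S_0$ with $\chi(S_0)\leq0$, is at most $|\chi(S_0)|$ in absolute value (\cite{Th}; see \cite{Ga2} for low regularity). Double $N$, $\cF$ and $S$ along $\partial N$. The doubled foliation has no compact leaf, so it is taut. Doubling multiplies both sides of the desired inequality by $2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.knots}]
Let $m,l$ be the meridian and the longitude of $J$, and let $K$ be the core of the surgery. Its meridian is $\mu=pm+ql$. A minimal Seifert surface of $J$ is a rational Seifert surface of $K$, of degree $|p|$ and Euler characteristic $1-2g$.

If the foliations are orientable, Theorem~\ref{t.transverse} makes $K$ transverse to $\cF$. Lemma~\ref{l.thurston} gives $p\,\theta(m)+q\,\theta(l)=\pm1$ and $|\theta(l)|\leq2g-1$. We take $a=\pm\theta(l)$.

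Otherwise $p$ is even, and the orientation cover restricts to the double cyclic cover of the exterior of $J$. The boundary of this cover has a basis $\hat m,l$, where $\hat m$ covers $m$ twice, and it is filled along $\frac p2\hat m+ql$. The Seifert surface lifts to a surface of degree $|p|/2\geq40(2g-1)$. The same argument gives $aq\equiv1$ modulo $p/2$.
\end{proof}

\subsection{Even and odd framings}
A framing of a knot $K$ is given by a normal vector field, or equivalently by a longitude $\lambda$. Together with the tangent vector, it determines a direct frame of $TM$ along $K$. Let $\tau$ be a direct trivialisation of $TM$ defined near $K$. Comparing the two frames gives an element of $\pi_1(SO(3))=\ZZ/2$. We say that $(K,\lambda)$ is \emph{even} for $\tau$ if this element is trivial, and \emph{odd} otherwise. For curves on a surface this is, up to the convention, Johnson's quadratic form \cite{Jo}.

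An Anosov flow with orientable foliations defines a direct trivialisation $\tau_X=(X,e^s,e^u)$, where $e^s$ spans $E^s$ and $e^u$ spans $E^u$.

\begin{lemm}\label{l.parity}
\begin{enumerate}
\item If $K$ is transverse to $\cF$, then $(K,\lambda)$ is even for $\tau_X$ if and only if $\theta(\lambda)$ is even.
\item Let $Y$ be an embedded pair of pants and $\tau$ a trivialisation of $TM$ along $Y$. Then at least one component of $\partial Y$, framed by $Y$, is odd for $\tau$.
\item Suppose that the foliations of $X$ are not orientable along a framed knot $K$. Then its preimage $\hat K$ in the orientation cover, with the lifted framing, is odd for the lifted flow.
\end{enumerate}
\end{lemm}
\begin{proof}
(1) Along $K$ we can deform $e^u$ to a vector tangent to $K$, keeping it transverse to $\cF$. Up to a constant rotation, the two frames then differ by a rotation about the tangent of $K$. This rotation makes $\pm\theta(\lambda)$ turns.

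(2) An identification of $Y$ with a planar domain gives a trivialisation $\tau_0$, made of the two coordinate fields and the normal to $Y$. The three boundary curves are odd for $\tau_0$, since their tangent vectors make one turn. Now $\tau$ differs from $\tau_0$ by a map $Y\to SO(3)$, whose classes on the three curves add up to zero.

(3) The deck transformation sends $(X,e^s,e^u)$ to $(X,-e^s,-e^u)$. Parametrise $\hat K$ by $\RR/2\ZZ$. The loop $\rho$ in $SO(3)$ comparing the two frames satisfies $\rho(t+1)=\rho(t)R$, where $R$ is a rotation of angle $\pi$. A lift to $SU(2)$ satisfies $\tilde\rho(t+1)=\tilde\rho(t)\tilde R$ for some lift $\tilde R$ of $R$. Since $\tilde R^2=-1$, we get $\tilde\rho(2)=-\tilde\rho(0)$.
\end{proof}

\subsection{The obstruction}

\begin{defi}
A framed knot $(K,\lambda)$ is \emph{$\delta$-small} if it has a rational Seifert surface $S$ with $\chi(S)<0$ and $[\partial S]=p\lambda+\ell\mu$, where $|\chi(S)|\leq\delta p$ and $|\ell|\leq\delta p$.
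\end{defi}

\begin{prop}\label{p.obstruction}
Let $X$ be any Anosov flow on $M$ and let $(K,\lambda)$ be a framed knot.
\begin{enumerate}
\item If $(K,\lambda)$ is $\frac1{40}$-small and the foliations are orientable on $M$, then $(K,\lambda)$ is even for $\tau_X$.
\item If $(K,\lambda)$ is $\frac1{80}$-small, then the foliations are orientable along $K$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By Theorem~\ref{t.transverse} we may assume that $K$ is transverse to $\cF$. Lemma~\ref{l.thurston} gives $p\,|\theta(\lambda)|\leq|\chi(S)|+|\ell|<p$. So $\theta(\lambda)=0$, and Lemma~\ref{l.parity}(1) applies.

(2) Suppose not. Then the preimage $\hat K$ of $K$ in the orientation cover is connected. The preimage of $S$ has Euler characteristic $2\chi(S)$ and boundary $p\hat\lambda+2\ell\hat\mu$. It is either connected or made of two components exchanged by the deck transformation. In both cases, one component shows that $(\hat K,\hat\lambda)$ is $\frac1{40}$-small. So it is even by (1), contradicting Lemma~\ref{l.parity}(3).
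\end{proof}

\section{Large Dehn twists and small knots}\label{s.twists}

\subsection{Stacks and twist blocks}
Fix a finite set $\cH$ of orientation preserving diffeomorphisms of $\Sigma$. Let $V=H^1(\Sigma;\RR)$, with its symplectic form and with a fixed norm. Let $\Lambda\subset V$ be the Lagrangian subspace of the classes which extend to $H$.

For a diffeomorphism $h$, let $C(h)$ be the product $\Sigma\times[0,1]$, whose bottom is identified with $\Sigma$ by the identity and whose top is identified with $\Sigma$ by $h$. A cohomology class of $C(h)$ equal to $u$ on the bottom is equal to $A(h)u$ on the top, where $A(h)=(h^{-1})^*$.

The \emph{stack} of a word $(h_1,\dots,h_k)$ in $\cH$ is obtained by gluing the top of each $C(h_i)$ to the bottom of $C(h_{i+1})$. It contains level surfaces $\Sigma_0,\dots,\Sigma_k$, each identified with $\Sigma$. We close it up into a manifold $M$ in one of two ways. Identifying $\Sigma_k$ with $\Sigma_0$ gives the mapping torus of $h_k\circ\dots\circ h_1$. Attaching a copy of $H$ to each of them gives the Heegaard gluing.

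Let $c$ be an oriented non-separating simple closed curve and $T_c$ a Dehn twist along $c$. A \emph{$c$-block} is a subword $(h_{j+1},\dots,h_{j+l})$ whose product is isotopic to a power $T_c^n$. The part of $M$ between $\Sigma_j$ and $\Sigma_{j+l}$ is then a copy of $C(T_c^n)$. The \emph{knot of the block} is $K=c\times\{\frac12\}$, with the framing $\lambda$ given by the surface.

We use the usual description of a Dehn twist as a surgery. Let $P_c$ be the exterior of $c\times\{\frac12\}$ in $C(id)$, with meridian $\mu_0$. The exterior of $K$ in the block is homeomorphic to $P_c$, compatibly with the identifications of the top and the bottom. This homeomorphism preserves $\lambda$ and sends the meridian $\mu$ of $K$ to $\mu_0+n\lambda$; we choose the direction of $T_c$ to get this sign. \emph{The piece $P_c$ does not depend on $n$.}

A class $u\in H^1(P_c;\RR)$ is determined by its bottom value $u^-\in V$ and by the number $u(\mu_0)$, and both can be chosen freely. We have $u(\lambda)=u^-(c)$. The top value is $u^+=u^-+u(\mu_0)\,c^*$, where $c^*\neq0$ is Poincar\'e dual to $c$, with the appropriate sign. Since $u(\mu)=u(\mu_0)+n\,u^-(c)$, we get
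$$u^+=u^--n\,u^-(c)\,c^*+u(\mu)\,c^*=A(T_c^n)u^-+u(\mu)\,c^*.$$
The second equality holds because the classes with $u(\mu)=0$ extend over the block.

\begin{defi}
A \emph{solution} for a $c$-block of $M$ is a family of vectors $u_i\in V$, indexed by $0\leq i\leq j$ and $j+l\leq i\leq k$, such that
\begin{align}
u_i&=A(h_i)u_{i-1}\quad\mbox{for the letters $h_i$ outside the block},\label{e.transport}\\
u_{j+l}&=A(T_c^n)u_j+c^*,\label{e.jump}
\end{align}
and which satisfies the \emph{closing condition}: $u_k=u_0$ for a mapping torus, and $u_0,u_k\in\Lambda$ for a Heegaard gluing. Its \emph{mass} is $\sum_i\|u_i\|$.
\end{defi}

\begin{prop}\label{p.small}
There is $\varepsilon_c>0$, depending only on $\cH$, $H$ and $c$, with the following property. If a $c$-block has a solution of mass less than $\varepsilon_c$, then its knot is $\frac1{80}$-small.
\end{prop}
\begin{proof}
The constants $C_i$ below depend only on $\cH$, $H$ and $c$. The solutions form an affine space defined over $\QQ$, so we may assume that the $u_i$ are rational. Let $m$ be the mass.

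Fix a triangulation of $\Sigma$. Extend it to each of the finitely many pieces $H$, $P_c$ and $C(h)$, $h\in\cH$. This triangulates the exterior $N$ of $K$. Represent the classes of $V$ by simplicial cocycles, by means of a rational linear map. For each piece, do the same with its cohomology classes, in such a way that the cocycles restrict to the chosen ones on the copies of $\Sigma$. This is possible because coboundaries extend.

A class on a piece is determined by its values on the copies of $\Sigma$; for $P_c$ this uses $c^*\neq0$. So the solution defines a class on each piece of $N$, and the corresponding cocycles fit together into a rational cocycle $z$ on $N$. It satisfies $z(\mu)=1$ and $z(\lambda)=u_j(c)$. The sum, over all tetrahedra, of the absolute values of $z$ on their edges is at most $C_1m$.

Choose an integer $p>0$ such that $pz$ is integral. The cocycle $pz$ defines a map $N\to\RR/\ZZ$ which is affine on each simplex and sends the vertices to $0$. The preimage of $\frac12$ is an oriented normal surface made of at most $C_1pm$ triangles and quadrilaterals. Up to sign, its boundary class is $p(\lambda-u_j(c)\mu)$.

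Cap off the inessential boundary curves by discs. Then join adjacent boundary curves of opposite orientations by annuli, until the boundary is coherently oriented. These operations do not decrease the Euler characteristic and do not increase the number of components. So the components $S_i$ of the resulting surface satisfy
$$\sum_i\bigl(3-\chi(S_i)\bigr)\leq C_2\,pm.$$
All the terms are positive, and the degrees $p_i$ add up to $p$. Hence some component has $p_i>0$ and $3-\chi(S_i)\leq C_2\,p_im$. Add a trivial handle to it. We obtain a rational Seifert surface $S$ with $\chi(S)<0$ and $|\chi(S)|\leq C_2\,p_im$, whose boundary class is $p_i(\lambda-u_j(c)\mu)$. As $|u_j(c)|\leq C_3m$, the proposition follows.
\end{proof}

\subsection{The state of a flow on a level surface}
Let $\cS$ be the disjoint union of the set of non-zero classes of $H^1(\Sigma;\ZZ/2)$ and the set of spin structures on $\Sigma$. It is a finite set on which $Mod(\Sigma)$ acts by push-forward. Its elements will be called \emph{states}. A trivialisation of $T\Sigma\oplus\RR$ defines a spin structure, and the parity of a simple closed curve framed by $\Sigma$ depends only on this spin structure.

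For each state $\xi$ we fix a non-separating simple closed curve $c(\xi)$ as follows.
\begin{itemize}
\item If $\xi$ is a cohomology class, we require $\xi(c(\xi))\neq0$.
\item If $\xi$ is a spin structure, we require $c(\xi)$ to be odd. This is possible by Lemma~\ref{l.parity}(2): since $g\geq2$, there is a pair of pants in $\Sigma$ bounded by three non-separating curves.
\end{itemize}

\begin{coro}\label{c.criterion}
Let $M$ be obtained by closing up the stack of $(h_1,\dots,h_k)$, and put $\varphi_j=h_j\circ\dots\circ h_1$. Assume that for every $\xi\in\cS$ there are an index $j$ and a $c$-block starting at $\Sigma_j$, with $c=c(\varphi_j\xi)$, which has a solution of mass less than $\varepsilon_c$.

Then the foliations of any Anosov flow on $M$ are orientable along $\Sigma_0$, but not on $M$.
\end{coro}
\begin{proof}
Let $X$ be an Anosov flow for which the conclusion fails. If its foliations are not orientable along $\Sigma_0$, let $\xi$ be the restriction of $w_1(E^s)$ to $\Sigma_0$. If they are orientable on $M$, let $\xi$ be the spin structure induced by $\tau_X$ on $\Sigma_0$.

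The stack is a product, so the state induced in the same way on $\Sigma_j$ is $\varphi_j\xi$. Take the block associated to $\xi$. Its framed knot is isotopic to the curve $c(\varphi_j\xi)\subset\Sigma_j$, and it is $\frac1{80}$-small by Proposition~\ref{p.small}. In the first case the foliations are not orientable along this knot, and in the second case the knot is odd. Both contradict Proposition~\ref{p.obstruction}.
\end{proof}

\section{Random words: proof of Theorem~\ref{t.random}}\label{s.random}

Let $\cH$ be a set of representatives of the support of the measure. We extend the random sequence to a two-sided independent sequence $\omega=(h_i)_{i\in\ZZ}$, and we denote the shift by $\sigma$. For $i\leq m$ put $A_{i,m}=A(h_m)\cdots A(h_{i+1})$ and $A_{m,i}=A_{i,m}^{-1}$.

\subsection{The stable and unstable spaces in cohomology}
The matrices $A(h)$, $h\in\cH$, generate $Sp(2g,\ZZ)$, which is Zariski dense in $Sp(V)$. The following statement combines Oseledets' theorem with results of Guivarc'h and Raugi \cite{GR} and of Goldsheid and Margulis \cite{GM}; see also \cite{BQ}.

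\begin{theo}[\cite{GR,GM}]\label{t.lyapunov}
The products $A_{0,m}$ have no zero Lyapunov exponent. Almost surely there are splittings $V=E^s_i\oplus E^u_i$ into Lagrangian subspaces, with $E_i^{s,u}(\omega)=E_0^{s,u}(\sigma^i\omega)$, such that:
\begin{itemize}
\item $E_i^s$ depends only on $(h_m)_{m>i}$, and $\|A_{i,m}|_{E^s_i}\|$ decays exponentially as $m\to+\infty$;
\item $E_i^u$ depends only on $(h_m)_{m\leq i}$, and $\|A_{i,m}|_{E^u_i}\|$ decays exponentially as $m\to-\infty$;
\item the laws of $E^s_i$ and $E^u_i$ give measure zero to every proper algebraic subset of the Lagrangian Grassmannian.
\end{itemize}
\end{theo}

In particular the following random variables are almost surely finite, and their laws do not depend on $i$:
$$R^s_i=\sum_{m\geq i}(1+m-i)\,\|A_{i,m}|_{E^s_i}\|,\qquad R^u_i=\sum_{m\leq i}(1+i-m)\,\|A_{i,m}|_{E^u_i}\|.$$

\subsection{Abundance of blocks with small solutions}
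We first ignore the closing condition.

\begin{lemm}\label{l.event}
For every non-separating curve $c$ there are integers $n,l$ and an event $\Omega_c$ of positive probability on which the following holds. The product $h_l\circ\dots\circ h_1$ is isotopic to $T_c^n$, and there are vectors $u_i$, for $i\leq0$ and $i\geq l$, satisfying \eqref{e.transport} and \eqref{e.jump} with $j=0$, such that
\begin{equation}\label{e.weight}
\sum_{i\leq0}(1-i)\|u_i\|+\sum_{i\geq l}(1+i-l)\|u_i\|<\frac{\varepsilon_c}2.
\end{equation}
\end{lemm}
\begin{proof}
For any $l\geq0$, the pairs $(E^u_0,R^u_0)$ and $(E^s_l,R^s_l)$ and the word $(h_1,\dots,h_l)$ are independent. The joint law of the two pairs does not depend on $l$. When $E_0^u$ and $E^s_l$ are transverse, write
$$c^*=w^s-w^u,\quad w^s\in E^s_l,\quad w^u\in E^u_0,\qquad\mbox{and put}\quad G=w^u(c).$$
The number $G$ is a rational function of the two Lagrangians. It is not identically zero: if $f\in V$ satisfies $f(c)=1$, there are transverse Lagrangians containing $f$ and $f+c^*$ respectively, and they give $G=1$. By Theorem~\ref{t.lyapunov} and Fubini's theorem, $G$ is almost surely defined and non-zero. So there are $\delta,B>0$, independent of $l$, such that the event
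\begin{equation}\label{e.good}
|G|\geq\delta\qquad\mbox{and}\qquad R^u_0\|w^u\|+R^s_l\|w^s\|\leq B
\end{equation}
has positive probability.

Choose $n$ such that $n\delta-1>2B/\varepsilon_c$. Write $T_c^n$, up to isotopy, as a word in $\cH$, and let $l$ be its length. Let $\Omega_c$ be the event that $(h_1,\dots,h_l)$ is this word and that \eqref{e.good} holds. On $\Omega_c$ put
$$u_0=\frac{w^u}{1+nG},\qquad u_l=\frac{w^s}{1+nG},$$
and extend by \eqref{e.transport}. Then
$$u_l-u_0=\frac{c^*}{1+nG}=\bigl(1-n\,u_0(c)\bigr)c^*,$$
which is \eqref{e.jump}. The left-hand side of \eqref{e.weight} is at most $B/(n\delta-1)<\varepsilon_c/2$.
\end{proof}

\begin{lemm}\label{l.ergodic}
Almost surely, for all large $k$ and all $\xi\in\cS$, there is $j\in[k/3,k/2]$ such that $\sigma^j\omega\in\Omega_{c(\varphi_j\xi)}$.
\end{lemm}
\begin{proof}
Let $O\subset\cS$ be an orbit of $Mod(\Sigma)$, with the uniform measure. The map $(\omega,\xi)\mapsto(\sigma\omega,h_1\xi)$ preserves the product measure on $\cH^\ZZ\times O$. It is the shift of an irreducible finite Markov chain, so it is ergodic. The set $\{(\omega,\xi):\omega\in\Omega_{c(\xi)}\}$ has positive measure. By Birkhoff's theorem, for almost every $\omega$ and every $\xi\in O$, the visits to this set have a positive asymptotic frequency. This implies the lemma.
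\end{proof}

\subsection{Closing up}
For $D>0$, let $\cB_k(D)$ be the event that $R^s_0<D$, that $R^u_k<D$, and that each of the pairs
$$(E^s_0,\Lambda),\qquad(E^u_k,\Lambda),\qquad(E^s_0,E^u_k)$$
is a splitting of $V$ whose two projections have norm less than $D$.

\begin{lemm}\label{l.tight}
For every $\eta>0$ there is $D$ such that $\cB_k(D)$ has probability at least $1-\eta$ for all large $k$.
\end{lemm}
\begin{proof}
The laws of $R^s_0$, $R^u_k$, $E^s_0$ and $E^u_k$ do not depend on $k$. The two spaces are almost surely transverse to $\Lambda$, by Theorem~\ref{t.lyapunov}. Since the shift is mixing, the law of $(E^s_0,E^u_k)$ converges to the product of the two laws. For this product, almost every pair is transverse, again by Theorem~\ref{t.lyapunov}. The conditions defining $\cB_k(D)$ are open, so the lemma follows.
\end{proof}

\begin{lemm}\label{l.closing}
Fix $c$ and $D$. The following holds for all $k$ larger than a constant depending on $c$ and $D$. Suppose that $\omega\in\cB_k(D)$ and that $\sigma^j\omega\in\Omega_c$ for some $j\in[k/3,k/2]$. Then the $c$-block starting at $\Sigma_j$ has a solution of mass less than $\varepsilon_c$:
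\begin{itemize}
\item in the Heegaard gluing of the word $(h_1,\dots,h_k)$;
\item for every $d\geq1$, in the mapping torus of this word repeated $d$ times, the block being taken in the first copy.
\end{itemize}
\end{lemm}
\begin{proof}
The constants in the notation $O(\cdot)$ do not depend on $k$, $d$ or $\omega$. Shift the family given by Lemma~\ref{l.event} to the position $j$, and restrict it to $[0,k]$. We get a family $u$ which satisfies \eqref{e.transport} and \eqref{e.jump} and has mass less than $\varepsilon_c/2$. By \eqref{e.weight}, $\|u_0\|+\|u_k\|=O(1/k)$.

For $a\in E^s_0$ and $b\in E^u_k$, put
$$y_i(a,b)=A_{0,i}\,a+A_{k,i}\,b,\qquad 0\leq i\leq k.$$
Adding $y(a,b)$ to $u$ preserves \eqref{e.transport} and \eqref{e.jump}. On $\cB_k(D)$ we have $\sum_i\|y_i\|\leq D(\|a\|+\|b\|)$, and
$$\|y_0-a\|\leq\frac Dk\|b\|,\qquad\|y_k-b\|\leq\frac Dk\|a\|.$$

For the Heegaard gluing we need $u_0+y_0\in\Lambda$ and $u_k+y_k\in\Lambda$. Project these two conditions along $\Lambda$, onto $E^s_0$ and $E^u_k$ respectively. We obtain a linear system in $(a,b)$ whose matrix is $Id+O(1/k)$ and whose right-hand side is $O(1/k)$. For large $k$ it has a solution with $\|a\|+\|b\|=O(1/k)$.

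For the mapping torus, index the copies of the word by $t\in\ZZ/d$, the first copy being $t=0$. On the copy $t$ we use the family $y(a_t,b_t)$, to which we add $u$ when $t=0$. The families must agree on the level surfaces shared by consecutive copies. This prescribes the vectors
$$y_k(a_t,b_t)-y_0(a_{t+1},b_{t+1}),\qquad t\in\ZZ/d,$$
and the sum of the norms of the prescribed values is at most $\|u_0\|+\|u_k\|$. Use the $\ell^1$ norm with respect to $t$. The operator of this system differs by $O(1/k)$ from
$$(a_t,b_t)_t\longmapsto(b_t-a_{t+1})_t.$$
As $V=E^s_0\oplus E^u_k$, the latter operator is invertible, and its inverse has norm at most $2D$. So for large $k$ the system has a solution with $\sum_t(\|a_t\|+\|b_t\|)=O(1/k)$.

In both cases we obtain a solution of mass less than $\varepsilon_c/2+O(1/k)$.
\end{proof}

\subsection{Concluding the proof of Theorem~\ref{t.random}}
Let $\eta>0$. There are only finitely many curves $c(\xi)$. By Lemmas~\ref{l.ergodic}, \ref{l.tight} and~\ref{l.closing}, for all large $k$ the following holds with probability at least $1-2\eta$: the hypothesis of Corollary~\ref{c.criterion} is satisfied by $H\cup_{\varphi_k}H$ and by all the manifolds $M_{\varphi_k^d}$, $d\geq1$. Assume that this is the case, and that one of these manifolds carries an Anosov flow. Its foliations are then orientable along $\Sigma_0$ but not on the whole manifold.

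This is impossible in $H\cup_{\varphi_k}H$, because $\pi_1(\Sigma_0)$ maps onto the fundamental group. In $M_{\varphi_k^d}$, it means that the orientation cover is the cyclic cover $M_{\varphi_k^{2d}}$. The lifted flow has orientable foliations, which contradicts Corollary~\ref{c.criterion} applied to $M_{\varphi_k^{2d}}$. As $\eta$ is arbitrary, the theorem is proved. \qed

\end{document}
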